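# Donaldson invariants are computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes the Donaldson invariants, with signs, of any triangulated closed oriented four-manifold with $b^+>1$. The main tool is a self-dual version of the gauge-invariant simplicial action of Christiansen and Halvorsen. It provides finite certificates that no bubbling occurs and that a given list of instantons is complete.

## 1. Introduction

Let $X$ be a closed, connected, oriented smooth four-manifold with $b^+>1$. For $w\in H^2(X;\mathbb Z)$, its Donaldson invariant [D2, KM] is a linear function
$$D_X^w:\operatorname{Sym}\big(H_0(X;\mathbb Z)\oplus H_2(X;\mathbb Z)\big)\to\mathbb Q .$$
It depends on a homology orientation. Reversing that choice negates all the functions $D_X^w$ at once. A PL four-manifold has a unique compatible smooth structure up to diffeomorphism, so $X$ can be specified by a combinatorial triangulation.

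**Theorem.** There is an algorithm which, given an oriented combinatorial triangulation of $X$, a cocycle representing $w$, and cycles representing $z_1,\dots,z_k\in H_0\cup H_2$, outputs the rational number $D_X^w(z_1\cdots z_k)$. The homology orientation is chosen by the algorithm and depends only on the triangulation.

There is no hypothesis on the fundamental group and no simple type assumption. For manifolds of simple type, a finite computation gives all degrees at once.

**Corollary.** Given a triangulated simply connected $X$ of simple type with $b^+\ge3$ odd, one can compute its Kronheimer–Mrowka basic classes and their coefficients.

**Previous results.** Manolescu, Ozsváth and Thurston [MOT] discuss the difficulty of finding algorithms for the Donaldson, Seiberg–Witten and Heegaard Floer invariants, all of which count solutions of nonlinear equations. They prove that the Ozsváth–Szabó mixed invariants are computable modulo 2. These are conjecturally the mod 2 Seiberg–Witten invariants, and this remains the general result recorded in the 2026 survey [Ma].

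Donaldson invariants have been determined for many families, using the structure theorem [KM] and cases of Witten's conjecture [GNY, FL2]. To my knowledge no general algorithm was known, even for simply connected manifolds. The analysis-free detections of exotic pairs in [RW] and [Hö] use other invariants, and concern manifolds with boundary and nonorientable manifolds respectively. Some smooth invariants, such as the trisection genus, are uncomputable [DKLR].

**Method.** Christiansen and Halvorsen [CH] couple the Wilson loops around the faces of a simplex through the mass matrix of Whitney forms, and restore gauge invariance by parallel transport between base points. Using the self-dual part of the mass matrix gives a discretization of the instanton equation for any metric and triangulation. Its configuration space is compact and needs no gauge fixing.

We prove a convergence theorem for this action (§4). It follows that, when certain instantons do not exist, some finite system of lattice inequalities has no solution, and a machine can verify this. The instantons that do exist are certified by Newton's method, as in validated numerics [NPW]. The algorithm uses unbounded searches, and I claim no bound on its running time.

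## 2. Preliminaries

### 2.1. Reductions

If $1-b_1+b^+$ is odd, the invariants above vanish by parity, so assume it is even. The general definition uses the blow-up identity
$$D_X^w(z)=D^{w+e}_{X\#\overline{\mathbb{CP}}{}^2}(ze),$$
where $e$ is the exceptional class [MM, KM]. We replace $X$ by its blow-up. Then $w$ is odd on an embedded sphere, so no flat $SO(3)$ connection has $w_2=w \bmod 2$.

The intersection form is now odd and indefinite, and $2\chi+3\sigma\equiv\sigma\pmod 8$. Hence there is a characteristic class of square $2\chi+3\sigma$, and $X$ is almost complex by Wu's theorem.

Put $d_i=4-\dim z_i$, and define $\kappa$ by
$$8\kappa-3(1-b_1+b^+)=\sum_i d_i .$$
The invariant is zero unless $\kappa>0$ and $\kappa+w^2/4\in\mathbb Z$, so assume both. Let $E$ be the $U(2)$ bundle with $c_1=w$ and $c_2=\kappa+w^2/4$, and fix a connection $\theta$ on $\det E$.

A superscript $0$ denotes the trace-free part, and $|a|^2=\operatorname{tr}a^*a$. An *instanton* is a unitary connection $A$ on a rank two bundle with determinant $(\det E,\theta)$ such that $F_A^{0,+}=0$. Its *energy* $\int|F_A^0|^2$ equals $8\pi^2(\kappa-j)$ for an integer $j$, which determines the bundle. Let $M_j$ be the space of these instantons, including reducible ones, modulo determinant one gauge transformations.

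### 2.2. Standard facts

**(F1) Uhlenbeck's theorems** [U1, U2; DK, Ch. 4]. On a ball, connections with small $L^2$ curvature and bounded $L^p$ curvature have Coulomb gauges bounded in $W^{1,p}$. Finite energy instantons extend over punctures. For smoothly converging metrics, a sequence in $M_j$ has a subsequence converging modulo gauge to a point of some $M_{j+l}$, $l\ge0$, smoothly away from at most $l$ points.

**(F2) Small energy regularity** [DK, §§2.3, 4.4]. There are absolute constants $\varepsilon_0,C_0>0$ with the following property. For a metric on the unit ball within $\varepsilon_0$ of the Euclidean metric in $C^{20}$, an instanton of energy $\mathcal E\le\varepsilon_0$ satisfies $|\nabla_A^aF_A^0(0)|\le C_0\sqrt{\mathcal E}$ for $a\le12$.

**(F3) Generic metrics** [KM, §2]. In our setting, for a dense set of smooth metrics every $M_j$ consists of irreducible connections and is regular, of dimension $\sum d_i-8j$. These connections remain irreducible on any connected open set whose mod 2 first homology surjects onto that of $X$.

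**(F4) Definition of the invariant** [DK, Ch. 9; KM, §2; FL1, §3]. Represent $z_i$ by a point or a connected oriented embedded surface $\Sigma_i$. Choose compact connected codimension zero neighbourhoods $N_i$ of the $\Sigma_i$, with $H_1(N_i;\mathbb Z/2)\to H_1(X;\mathbb Z/2)$ onto, such that
$$\sum_{i:\,x\in N_i}d_i\le4\qquad\text{for all }x\in X.\tag{1}$$
These exist by general position, after attaching loops to the $\Sigma_i$.

Let $\mu(z_i)=-\frac14p_1(\mathbb V)/z_i$, where $\mathbb V$ is the universal adjoint bundle. On the space of irreducible connections over $N_i$, a multiple of $\mu(z_i)$ is represented as follows. For a surface, take the zero set of a section of a line bundle. For a point $x$, take the dependence locus of two sections of $\mathbb V_x\otimes\mathbb C$. Such sections can be chosen transverse to any countable family of smooth maps from manifolds.

Suppose all intersections of these representatives with all $M_j$ are transverse. Then $D_X^w(z_1\cdots z_k)$ is their intersection number in $M_0$, divided by the product of the multiples.

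**(F5) Orientations** [D1, §3; DK, §7.1]. An orthogonal almost complex structure $J$ makes the symbol of $\mathcal D_A=d_A^*\oplus\sqrt2\,d_A^+$ complex linear, and so orients its determinant line. For a homology orientation depending only on the homotopy class of $J$, Donaldson's orientation is
$$\epsilon(w)=(-1)^{(w^2+K_J\cdot w)/2}$$
times this complex orientation. Here $K_J$ is the canonical class.

This is often stated for Kähler surfaces, but integrability is not needed. On $\mathbb C\oplus\det E$, the comparison is the parity of the index of $\bar\partial+\bar\partial^*$ on $(\det E)^{-1}$. That index is $(w^2+K_J\cdot w)/2$ plus a constant independent of $w$. Other values of $c_2$ are reached by excision in a ball, where $J$ may be taken standard.

### 2.3. An algebraic model

We use the decidability of real closed fields and the computability of maps induced on homology by semialgebraic maps [BPR]. Write $\pi$ for nearest point projection onto a submanifold of Euclidean space.

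**Lemma 1.** From the input one can compute the following objects, defined over the real algebraic numbers.

1. A nonsingular algebraic model of $X$, a smooth semialgebraic triangulation $K$ of it by a subdivision of the input complex, and a polynomial two-form $\omega$ with $\omega\wedge\omega>0$. These depend only on the input complex.
2. Smooth semialgebraic models of $\Sigma_i$ and $N_i$, and of $E$ as a subbundle of a trivial bundle.

*Proof.* An algebraic model exists by the Nash–Tognoli theorem [BCR, Ch. 14]. Take a smooth triangulation, replace it by its secant map on a fine edgewise subdivision, and compose with $\pi$. The result is again a smooth triangulation [Mu, §§8–9].

For a fixed subdivision and fixed degrees, the required conditions are first order in the coefficients. They say that the variety is nonsingular and that the map is a homeomorphism which is an immersion on each closed simplex. So algebraic coefficients suffice, and exhaustive search finds them. The form $\omega$ exists by polynomial approximation of an almost Hermitian form, and is also found by search.

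For the second part, search among the following objects:

- embeddings $\pi\circ(\text{polynomial map})$ of nonsingular algebraic surfaces;
- regular superlevel sets of polynomials;
- spectral subbundles of polynomial Hermitian matrices with a spectral gap.

Suitable ones exist by polynomial approximation. Condition (1), the homological conditions and the Chern classes can all be checked. ∎

Let $B_0$ be the projected connection on $E$, and take $\theta=\det B_0$. For any metric, $\omega^+$ is nowhere zero and determines $J$. The homotopy class of $J$ is independent of the metric, and $K_J$ is computable. Distances and balls in $X$ refer to the ambient Euclidean distance.

A constant is *effective* if a bound for it can be computed from the model, the rational data defined in §3, and the bounds named in the statement. The model supplies a finite atlas with computable bounds on derivatives of every order. Constants arising from Taylor's formula, Gronwall's inequality, Sobolev inequalities and integration by parts are therefore effective. Rational values for the two absolute constants in (F2) are built into the algorithm.

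All constants $C$ and $O(\cdot)$ in our estimates are effective. Compactness arguments are never used to supply a constant to the algorithm.

## 3. The invariant in terms of Wilson loops

A *polygon* is the image under $\pi$ of a piecewise linear path in a tubular neighbourhood of $X$. Fix a rational $r>0$ such that $\pi$ maps the ambient $3r$-neighbourhood of each $\Sigma_i$ into the interior of $N_i$. Fix a computable smooth function $\beta$ supported in $(-1,1)$, with $\beta(0)=1$.

Let $p\in\Sigma_i$ be algebraic, and let $\gamma$ be a polygonal loop at $p$ in the interior of $N_i$ with algebraic vertices. For $x\in\Sigma_i$ near $p$, let $\gamma_x$ be the loop at $x$ obtained by conjugating $\gamma$ by $\pi[x,p]$. Put $Y_i=\Sigma_i\times\mathbb{CP}^1$. The *elementary sections* are
$$\tau(A,x,[\zeta_0:\zeta_1])=\zeta_a\,\beta(|x-p|^2/r^2)\operatorname{Hol}_A(\gamma_x)^0\in\mathfrak{sl}(E_x)\otimes\mathcal O(1),\qquad a=0,1 .$$
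They are gauge equivariant, depend only on $A|_{N_i}$, and make sense on any rank two bundle.

If $A|_{N_i}$ is irreducible, its holonomies span $\operatorname{End}(E_x)$ by Burnside's theorem. Our loops give a dense set of holonomies. So the elementary sections span the fibre at every point of $Y_i$.

*Data* $\mathfrak d=(g,s_1,\dots,s_k)$ consist of a smooth metric and, for each $i$, a series $s_i$ of elementary sections with complex coefficients. The series must converge uniformly, and in $C^1$ on bounded sets of $H^6$ connections. Convergence of data means convergence of the $s_i$ in these two senses and smooth convergence of $g$.

Data are *rational* if the sums are finite with coefficients in $\mathbb Q(\sqrt{-1})$, and $g$ is the restriction of a rational polynomial tensor. Rational data can be enumerated, and all data are limits of rational data.

For $I\subset\{1,\dots,k\}$ put $Y_I=\prod_{i\in I}Y_i$ and
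$$Z(j,I)=\{([A],y)\in M_j\times Y_I:\ s_i(A,y_i)=0\text{ for all }i\in I\}.$$
Call $(j,I)$ *relevant* if $0\le j\le\kappa$ and $\sum_{i\notin I}d_i\le4j$. There are finitely many relevant pairs. Exactly one has $j=0$, and for it we write simply $Z$ and $Y$.

At a point of $Z$, the operator $L=(\mathcal D_A,Ds)$, acting on variations of $(A,y)$, has index zero. Call $\mathfrak d$ **good** if

- $Z(j,I)=\varnothing$ for every relevant pair with $j\ge1$, and
- $L$ is invertible at every point of $Z$.

In that case each point of $Z$ has a sign, given by the complex orientation in (F5) and the orientation of $Y$.

**Proposition 2.** Good rational data exist. For any good data, $Z$ is finite and its signed count satisfies
$$D_X^w(z_1\cdots z_k)=\epsilon(w)\,4^{-k}\,\#Z.\tag{2}$$

*Proof. Stability.* Let $\mathfrak d_n\to\mathfrak d$ with $\mathfrak d$ good. Take points of $Z_{\mathfrak d_n}(j,I)$ for a relevant pair. By (F1), a subsequence converges to a point of $M_{j+l}$ away from at most $l$ points.

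The equation $s_i=0$ passes to the limit whenever $N_i$ misses those points. By (1), the limit lies in a relevant $Z(j+l,I')$. Hence $j=l=0$, and the convergence is smooth on $X$.

For the constant sequence of data, this shows that $Z$ is compact, and thus finite. In general, together with the implicit function theorem, it shows that $\mathfrak d_n$ is good for large $n$ and has the same signed count.

*Transverse data.* Given any data, perturb the metric to satisfy (F3). Add to each $s_i$ a series $\sum c_\alpha\tau_\alpha$ over all its elementary sections. Take the $c_\alpha$ independent and uniform in discs whose radii are small and decrease fast enough for smooth convergence on compact subsets of the moduli spaces, and on bounded sets of connections when $\Sigma_i$ is a point.

Locally, finitely many $\tau_\alpha$ span the fibres. By the theorems of Sard and Fubini, almost surely every $Z(j,I)$ is regular. For the same reason, the point representatives are transverse in the sense of (F4). Indeed, for a point class $s_i=\zeta_0s_{i0}+\zeta_1s_{i1}$, so $s_i=0$ describes the dependence locus of two sections.

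A relevant $Z(j,I)$ has dimension
$$\sum_{i\notin I}d_i-8j\le-4j .$$
So these transverse data are good. By stability, nearby rational data are good too.

*The count.* By stability and density, it suffices to prove (2) for transverse data. Integrating $c_3(\mathbb V_{\mathbb C}\otimes\mathcal O(1))$ over $\mathbb{CP}^1$ gives $c_2(\mathbb V_{\mathbb C})=-p_1(\mathbb V)$. Integrating it over $Y_i$ therefore gives $4\mu(z_i)$.

The point representatives are already those of (F4). Replace the surface representatives, one at a time, by those of (F4), chosen transverse to all the previous intersections.

At each replacement, the other $k-1$ conditions cut out an oriented surface. This surface is compact: by (1), a limit losing $j\ge1$ units of charge would lie in a regular intersection of dimension at most $2+4j-8j<0$. After division by their multiples, the old and new representatives both evaluate $\mu(z_i)$ on this closed surface. So the normalized count is unchanged, and at the end it is the count in (F4). ∎

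From now on the data are rational, but not necessarily good.

## 4. The simplicial self-dual action

Let $K_n$ be the $2^n$-fold edgewise subdivision of $K$ [EG], and put $h=2^{-n}$. These triangulations are nested and uniformly shape regular, with simplices of diameter comparable to $h$.

Let $\lambda_v$ be the barycentric coordinates and $\lambda_f$ the Whitney two-forms, so that $|\lambda_f|\le Ch^{-2}$. Let $\mathcal I_h$ be Whitney interpolation, so that $\mathcal I_h\alpha=\sum_f(\int_f\alpha)\lambda_f$ on two-forms. It commutes with $d$ and is uniformly bounded in the supremum norm. On each simplex it fixes forms that are constant in affine coordinates.

A *lattice field* assigns to each oriented edge a unitary map $U_{vu}:E_u\to E_v$. We require that $U_{uv}=U_{vu}^{-1}$ and that $\det U_{vu}$ is parallel transport for $\theta$. Put $U_{vv}=1$. Lattice fields form a product of three-spheres, on which $\prod_vSU(E_v)$ acts.

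Multiplication along subdivided edges *coarsens* a field on $K_n$ to a field on $K_m$ for $m\le n$. A connection $A$ has a *sample* $U^A$, given by its parallel transports. If $A$ lives on another bundle with the same determinant, we use determinant preserving identifications of the fibres at the vertices.

For an oriented face $f$ with base vertex $u$, let $H_f$ be the product of $U$ around $\partial f$. For a four-simplex $T\supset f$ with base vertex $o$, put
$$W_f=U_{ou}(1-H_f)^0U_{uo},\qquad \mathcal F_T(U)=\sum_{f\subset T}\lambda_f\otimes W_f .$$
Define
$$S_T(U)=\int_T|\mathcal F_T|^2,\qquad S_T^+(U)=\int_T|\mathcal F_T^+|^2=\sum_{f,f'}\Big(\int_T\lambda_f^+\cdot\lambda_{f'}^+\Big)\operatorname{Re}\operatorname{tr}(W_f^*W_{f'}).$$
The first is the action of [CH], with all trace-free curvatures transported to one vertex. The second is its self-dual part. Both are nonnegative, gauge invariant and computable. The same formulas make sense without the determinant condition.

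We also discretize $|s_i|$. Take a finite $h$-net of algebraic points $y=(x,\zeta)$ in $Y_i$. Along each loop $\gamma_x$ occurring in $s_i$, choose $O(1/h)$ points at spacing at most $ch$, with $c$ small and effective. At each point choose a vertex whose barycentric coordinate exceeds $1/6$. Use the same vertex at the base point $x$ for all the loops.

Consecutive chosen vertices are equal or adjacent, so they form an edge loop. Replace each holonomy in $s_i$ by the product of $U$ along this edge loop, and take the norm. Interpolate these numbers over $Y_i$ by a computable partition of unity with supports of diameter $O(h)$. This gives a computable gauge invariant function $\sigma_i^n(U,y)$.

**Lemma 3 (consistency).** Let $B$ be a smooth unitary connection. The constants below depend effectively on $b$.

(a) If $|B|,|F_B|\le b$ in a trivialization over $T$, then $\mathcal F_T(U^B)=\mathcal I_hF_B^0+O(h)$ in that trivialization.

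(b) If $B$ is an instanton with $|F_B^0|,|\nabla_BF_B^0|\le b$ on $T$, then
$$|1-H_f|\le Ch^2,\qquad S_T^+\le Ch^2\operatorname{vol}T,\qquad S_T\le\int_T|F_B^0|^2+Ch\operatorname{vol}T .$$

(c) If $|F_B|\le b$ on all closed vertex stars meeting $N_i$, then $|s_i(B,\cdot)|$ is $C$-Lipschitz and $\sigma_i^n(U^B,y)=|s_i(B,y)|+O(h)$.

*Proof.* Contract $\partial f$ across $f$ and differentiate the holonomy. This expresses $1-H_f$ as the integral over $f$ of $F_B$, multiplied on both sides by parallel transports along paths of length $O(h)$. In (a) these transports are $1+O(h)$. Thus $W_f=\int_fF_B^0+O(h^3)$, which proves (a).

For (b), use radial gauge in the affine coordinates of $T$. Then $B=O(h)$, and $F_B^0$ is a constant form plus $O(h)$. So (a) gives $\mathcal F_T=F_B^0+O(h)$, and the estimates follow.

For (c), the same holonomy formula gives $|1-\operatorname{Hol}|\le Cb\cdot\text{area}$ for the boundary of any disc. Moving $x$ to $x'$ changes $\gamma_x$, up to conjugation, by two triangles of area $O(|x-x'|)$. This gives the Lipschitz bound.

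A loop and its edge loop differ by conjugates of $O(1/h)$ loops. Each has length $O(h)$ and lies in a closed star, so it bounds a cone of area $O(h^2)$. The two holonomies therefore agree up to $O(h)$, after a conjugation common to all the loops at $x$. ∎

The next result is the converse. It assumes no bound on discrete derivatives of the curvature.

**Proposition 4 (convergence).** Let $V\subset X$ be finite, and let $U_n$ be lattice fields on $K_n$ for infinitely many $n$. Suppose that, for each compact subset of $X\setminus V$, the four-simplices $T$ meeting it satisfy
$$\limsup_n\,\max_{T,\ f\subset T}h^{-2}|1-H_f|<\infty,\qquad \sum_TS_T^+(U_n)\to0,\qquad \limsup_n\sum_TS_T(U_n)\le\mathcal E .$$
Then there are an instanton $A$ on $X$ of energy at most $\mathcal E$, and a subsequence, with these properties.

(a) For each $m$, the coarsenings of $U_n$ to $K_m$ converge to a sample of $A$ on the edges missing $V$.

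(b) If $N_i\cap V=\varnothing$ and $y_n\to y$ in $Y_i$, then $\sigma_i^n(U_n,y_n)\to|s_i(A,y)|$.

*Proof. Interpolation.* We use the projector construction familiar from almost flat bundles [CGM]. Other interpolations of lattice fields appear in [Lü, PS].

Choose smooth functions $\chi_v\ge0$ supported in the open stars, with $\sum\chi_v^2=1$ and $|d\chi_v|\le C/h$. They can be obtained by mollifying $(\lambda_v-\frac1{10})_+$ and normalizing. Define a Hermitian endomorphism of $\bigoplus_vE_v$ by
$$Q(x)_{vu}=\chi_v(x)\chi_u(x)\,U_{vu},\qquad U=U_n .$$

On a simplex $T$ where the face bound holds, identify each $E_v$ with $E_o$ by $U_{ov}$. Then
$$Q=Q_0+O(h^2),\qquad dQ=dQ_0+O(h),\qquad Q_0=(\chi_v\chi_u)\otimes1 .$$
Here $Q_0$ is a rank two projection whose projected connection is flat.

For small $h$, the spectral projection $\Pi$ of $Q$ for $(\frac12,\infty)$ is smooth, has rank two, and satisfies the same two estimates. Let $B_n$ be the projected connection on its image. Since $dQ_0=O(1/h)$, the curvature $\Pi\,d\Pi\wedge d\Pi\,\Pi$ of $B_n$ is $O(1)$.

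The fibre at a vertex $v$ is $E_v$. On an edge $uv$, the matrix $Q$ is already a projection, and the sections $(\chi_u\xi,\chi_vU_{vu}\xi)$ are parallel. So the sample of $B_n$ is exactly $U_n$.

*The limit.* Cover $X\setminus V$ by countably many small balls, and apply (F1) with $p>4$. Along a diagonal subsequence, the Coulomb gauge connection forms converge weakly in $W^{1,p}$ and uniformly. The transition functions are locally bounded in $W^{2,p}$ and converge too. We obtain a bundle $E'$ over $X\setminus V$ with a connection $A$.

In each of these gauges,
$$\mathcal I_hF_{B_n}=d\,\mathcal I_hB_n+\mathcal I_h(B_n\wedge B_n).$$
We have $\mathcal I_hB_n\to A$ and $\mathcal I_h(B_n\wedge B_n)\to A\wedge A$ locally uniformly. The left side is bounded, so it converges to $F_A$ weakly in $L^2_{\rm loc}$.

By Lemma 3(a), the piecewise defined forms $\mathcal F_T(U_n)$ converge weakly to $F_A^0$. Weak lower semicontinuity, applied with a partition of unity, gives
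$$F_A^{0,+}=0,\qquad \int_{X\setminus V}|F_A^0|^2\le\mathcal E .$$

*The determinant.* The integral of $\operatorname{tr}F_{B_n}-F_\theta$ over a face lies in $2\pi\sqrt{-1}\,\mathbb Z$ and is $O(h^2)$. So it vanishes for large $n$, and the weak convergence gives $\operatorname{tr}F_A=F_\theta$. Thus $F_A^+$ is smooth, and elliptic regularity in Coulomb gauge shows that $A$ is smooth.

Pass to a further subsequence so that, at every vertex $v\notin V$ of every $K_m$, the identifications of the fibres converge to a unitary map $\iota_v:E_v\to E'_v$. In these frames the coarsened fields converge to the parallel transports of $A$.

The elements $\det\iota_v$ are then parallel along all edges missing $V$, for the flat connection $\theta^{-1}\otimes\det A$. So they extend to a parallel isomorphism $\det E\cong\det E'$. By (F1), $A$ extends to an instanton on $X$, and (a) holds.

Finally, uniform convergence of the local connection forms and transition functions implies convergence of holonomies. Lemma 3(c), applied to $B_n$, gives (b). ∎

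### The finite systems

Fix an effective $n_0$ such that, for $n\ge n_0$, the sum of $h$ and the diameter of any vertex star is less than $2^{-n/2}/10$.

Suppose we are given $I$, an integer $l\ge0$, a computable number $\mathcal E$, and a computable sequence of bounds $b_m$. The unknowns of the system $\mathsf S_n(I,l,\mathcal E,b)$ are a set $V$ of at most $l$ vertices of $K_n$, a lattice field $U$, and a point $y\in Y_I$.

Let $\mathcal T_m$ be the set of four-simplices having a vertex at distance at least $2^{-m}$ from $V$. If $V$ is empty, this is the set of all four-simplices. For each $1\le m\le n/2$ we require
$$\begin{aligned}
&|1-H_f|\le\Lambda_mh^2&&\text{for }f\subset T\in\mathcal T_m,\\
&\sum_{T\in\mathcal T_m}S_T^+\le\Lambda_mh,\qquad\sum_{T\in\mathcal T_m}S_T\le\mathcal E+\Lambda_mh,\\
&\sigma_i^n(U,y_i)\le\Lambda_mh&&\text{for }i\in I\text{ with }\operatorname{dist}(N_i,V)\ge2^{2-m}.
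\end{aligned}$$
The constant $\Lambda_m$ is computed from $b_m$ by Lemma 3, independently of $n$, so that the first of the following properties holds.

**(S1)** Suppose $([A],y)\in Z(j,I)$. Suppose that, for each $m\le n/2$, on $\bigcup\mathcal T_m$ the connection $A$ has energy at most $\mathcal E$ and satisfies $|F_A^0|,|\nabla_AF_A^0|\le b_m$. Then $(V,U^A,y)$ solves $\mathsf S_n$.

**(S2)** If $\mathsf S_n$ is solvable for infinitely many $n$, then some $Z(j',I')$ is nonempty, where
$$8\pi^2(\kappa-j')\le\mathcal E,\qquad I'\subset I,\qquad\sum_{i\in I\setminus I'}d_i\le4l .$$

To prove (S2), pass to a subsequence along which the sets $V$ and the points $y$ converge. Apply Proposition 4 to the limiting set. Let $I'$ consist of the $i\in I$ for which $N_i$ misses that set, and use (1).

**(S3)** If $\mathsf S_n$ has no solution, a finite computation verifies this.

Indeed, for each of the finitely many sets $V$, the largest violation of the inequalities is a computable continuous function on a product of spheres and $Y_I$. Its minimum can be approximated to any accuracy using finite nets. There is no solution exactly when all these minima are positive.

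## 5. Two effective estimates

The dimension count in §3 requires each bubble point to cost a full unit of charge. We therefore need a sharp form of (F2). Put
$$l_0=\lfloor\kappa\rfloor+1,\qquad\delta=1/l_0 .$$
Call a ball *heavy* for an instanton if it carries energy greater than $8\pi^2-\delta$.

**Lemma 5.** There are effective $r_0,C>0$ with the following property. If $\rho\le r_0$ and the ball of radius $\rho$ about $x$ is not heavy, then $|\nabla_A^aF_A^0(x)|\le C\rho^{-2-a}$ for $a\le12$.

*Proof.* Take coordinates centred at $x$ with $g(x)$ Euclidean. For effective $c$ and $r_0$, the coordinate ball of radius $c\rho$ lies in the given ball, and all its subballs satisfy the metric hypothesis of (F2) after rescaling. Twisting by a local square root of $\theta^{-1}$, regard $A$ as an $SU(2)$ connection.

Put $\rho_t=4^{-t}c\rho$. One of the disjoint annuli $\rho_t/2<|x'|<2\rho_t$, for $1\le t\le q$, has energy at most $8\pi^2/q$. For large $q$, (F2) shows that the curvature on the sphere $|x'|=\rho_t$, rescaled to unit radius, is $O(q^{-1/2})$.

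Take radial gauges on two overlapping caps of this sphere. Their transition function has derivative $O(q^{-1/2})$, so it is that close to a constant. Patching gives a trivialization on the sphere with connection form $\alpha=O(q^{-1/2})$. Therefore
$$\int_{S^3}\operatorname{tr}\big(\alpha\wedge F-\tfrac13\alpha^3\big)=O(1/q).$$

By the Chern–Simons formula and anti-self-duality, the energy inside the sphere is within $C/q$ of $8\pi^2\mathbb Z$. Choose $q$ so that $C/q<\min(\delta,\varepsilon_0)$. That energy is at most $8\pi^2-\delta$, so it is less than $\varepsilon_0$. Now apply (F2) on the ball of radius $\rho_t\ge4^{-q}c\rho$. ∎

For lattice fields on $K_m$ define
$$\Delta_m(U,U')=\min_{G\in\prod_v SU(E_v)}\ \max_{uv}|G_vU_{vu}-U'_{vu}G_u| .$$

**Lemma 6.** Given $b$ and $\varepsilon>0$, one can compute $m$ with the following property. Let $A,B$ be smooth connections on $E$ with determinant $\theta$, whose trace-free curvatures and their first twelve covariant derivatives are bounded by $b$. If $\Delta_m(U^A,U^B)<4^{-m}$, then $\|u(A)-B\|_{H^6}<\varepsilon$ for some determinant one gauge transformation $u$.

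*Proof.* We use a relative version of the Laplacian gauge of Vink and Wiese [VW]. Put $h=2^{-m}$. The bundle $\mathbb R1\oplus\mathfrak{su}(E)$ carries the metric connection
$$\nabla\phi=\nabla_B\circ\phi-\phi\circ\nabla_A .$$
Its nonzero elements are positive multiples of special unitary maps.

Let $G$ attain the minimum defining $\Delta_m$. Extend $G_v$ over the star of $v$ by radial parallel transport, obtaining $\widetilde G_v$. The curvature bounds give $\nabla\widetilde G_v=O(h)$. Together with the hypothesis, they give $\widetilde G_v-\widetilde G_u=O(h^2)$ on each simplex containing $u$ and $v$.

Since $\sum d\lambda_v=0$, the Lipschitz section $\phi_0=\sum\lambda_v\widetilde G_v$ satisfies
$$\nabla\phi_0=O(h),\qquad|\phi_0|=\sqrt2+O(h^2).$$
So a lowest eigensection $\phi$ of $\nabla^*\nabla$, normalized in $L^2$, has $\|\nabla\phi\|_2\le Ch$.

Commuting derivatives in the eigenvalue equation and integrating by parts gives $\|\nabla^a\phi\|_2\le C$ for $a\le11$. Only the metric and the stated curvature bounds enter these estimates. We also have
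$$\|\nabla^a\phi\|_2^2\le2\|\nabla^{a-1}\phi\|_2\|\nabla^{a+1}\phi\|_2 .$$
By induction, $\|\nabla^a\phi\|_2\le Ch^{1/512}$ for $1\le a\le10$. The inequalities of Sobolev and Kato give the same bound in the supremum norm for $1\le a\le7$.

For effectively small $h$, it follows that $|\phi|$ is close to a positive constant. So $u=\sqrt2\,\phi/|\phi|$ is a determinant one gauge transformation. The difference $u(A)-B=-(\nabla u)u^{-1}$ and its first six $B$-covariant derivatives are $O(h^{1/512})$. ∎

In Lemma 6 the $H^6$ norm is defined using $B$. It is effectively equivalent to the norm defined using $B_0$ whenever a bound on $\|B-B_0\|_{C^6}$ is known, as it will be below.

## 6. Certifying a solution and its sign

Call a section *rational* if it is the projection of an ambient polynomial section with rational coefficients. Such sections are dense in every $C^a$ and $H^a$, and their Sobolev inner products are computable.

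Fix a finite computable oriented atlas of the even-dimensional manifold $Y$, modelled on $\mathbb C^q$. Fix also trivializations of the target bundles of the $s_i$ over its charts. Put
$$\mathcal H=H^6(\Lambda^1\otimes\mathfrak{su}E)\oplus\mathbb C^q,\qquad \mathcal H'=H^5\big((\Lambda^0\oplus\Lambda^+)\otimes\mathfrak{su}E\big)\oplus\mathbb C^{3k}.$$
Let $B-B_0$ be rational. Let $y$ be a rational point of a chart, at least a fixed small distance from its boundary. Define
$$\Psi(\alpha,t)=\big(d_B^*\alpha,\ \sqrt2F^{0,+}_{B+\alpha},\ s(B+\alpha,y+t)\big),\qquad L=D\Psi(0):\mathcal H\to\mathcal H'.$$

We have $H^6\subset C^3$, and holonomy solves a linear ordinary differential equation. So $\Psi$ is computable. Its first two derivatives have effective bounds on a fixed ball, in terms of a bound on $\|B-B_0\|_{C^{13}}$.

**Lemma 7.** If $L$ is invertible, a finite certificate proves this and gives a bound on $\|L^{-1}\|$. The sign of $L$ can then be computed. Near any smooth pair at which the linearization is invertible, one bound can be certified for all rational pairs sufficiently close in $C^{13}\times Y$.

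*Proof.* Call an operator *effectively compact* if one can compute norm approximations to it, of any accuracy, of the form $\sum\langle\cdot,u_a\rangle v_a$ with rational $u_a,v_a$. Its norm is then computable by finite-dimensional linear algebra. The class is preserved by composition on the left with computable operators having effective norm bounds.

Let $\mathcal D=\mathcal D_{B_0}$, with formal adjoint $\mathcal D^\dagger$, and let $P_a=\sum_{c\le a}(\nabla^c)^*\nabla^c$. The positive elliptic operators $1+\mathcal D^\dagger\mathcal D$ and $P_a$ have computable inverses. Indeed, one searches for a rational section with small residual, and bounds the error by the energy estimates obtained from integration by parts.

The inclusion $H^a\to H^{a-1}$ is effectively compact. To see this, localize by a partition of unity and truncate Fourier series at frequency $R$, with error $O(1/R)$. The coefficient functionals have the form $\langle\cdot,f\rangle_{L^2}=\langle\cdot,P_a^{-1}f\rangle_{H^a}$, with $f$ smooth and computable. Consequently an operator on $H^6$ which extends computably to $H^5$, with an effective bound, is effectively compact.

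Put $\mathcal P=(1+\mathcal D^\dagger\mathcal D)^{-1}\mathcal D^\dagger$. Extend $\mathcal D$ and $\mathcal P$ by zero on the finite-dimensional summands. The preceding criterion applies to $L-\mathcal D$ and to $\mathcal P\mathcal D-1$. After integration by parts, it also applies to $\mathcal RL$ for any rational finite rank operator $\mathcal R:\mathcal H'\to\mathcal H$. We can therefore search for $\mathcal R$ with
$$\|(\mathcal P+\mathcal R)L-1\|<\tfrac12.\tag{3}$$

Since $L$ has index zero, (3) proves that it is invertible, with $\|L^{-1}\|\le2(\|\mathcal P\|+\|\mathcal R\|)$. It also makes $L^{-1}$ computable by a Neumann series.

Conversely, if $L$ is invertible then $L^{-1}-\mathcal P$ is compact, so a suitable $\mathcal R$ exists. The same $\mathcal R$ works for nearby operators, which proves the last assertion.

For the sign, let $\mathcal D^c$ be the complex linear part of $\mathcal D$. It differs from $\mathcal D$ in order zero, and has index zero as a map $\mathcal H\to\mathcal H'$. Some complex linear finite rank perturbation $L^c$ of it is therefore invertible. We find one by applying test (3) to a dense computable family of such perturbations with smooth coefficients.

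An invertible complex linear operator has positive sign. So the sign of $L$ is the Leray–Schauder degree of
$$(L^c)^{-1}L=1+\mathcal C,\qquad\mathcal C=(L^c)^{-1}(L-L^c).$$
The operator $\mathcal C$ is effectively compact, and we have an upper bound for $\|(1+\mathcal C)^{-1}\|$. Compute a finite rank $\mathcal C'$ with $\|\mathcal C-\mathcal C'\|\,\|(1+\mathcal C)^{-1}\|<1$. The degree is the sign of the nonzero computable number $\det(1+\mathcal C')$. ∎

Suppose now that an integer $M$ is a certified strict upper bound for both $\|B-B_0\|_{C^{13}}$ and $\|L^{-1}\|$. Compute $\rho=\rho(M)>0$ such that $\|D\Psi-L\|\le1/(2M)$ on the ball of radius $\rho$. Take $\rho$ small enough that this also holds when $d_B^*$ in $D\Psi(\alpha,t)$ is replaced by $d_{B+\alpha}^*$.

Call $(B,y,M)$ a **certified approximation** if, in addition,
$$\|\Psi(0)\|<\rho/(2M).$$
The map $\xi\mapsto\xi-L^{-1}\Psi(\xi)$ is then a contraction of that ball. Its fixed point is computable and is the only zero of $\Psi$ in the ball. It defines a point of $Z$ whose linearization is invertible and has the same sign as $L$.

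**Lemma 8.** Suppose a bound is known for $|\nabla_A^aF_A^0|$, $a\le12$, on all of $Z$. One can compute $\varepsilon(M)>0$ and $m(M)$ with the following properties. To a certified approximation associate the open *box*
$$\mathcal B=\{(U,y'):\ \Delta_m(U,U^B)<4^{-m},\ \operatorname{dist}(y',y)<\varepsilon\},$$
where $U$ is a lattice field on $K_m$.

(a) A point of $Z$ whose sample lies in $\mathcal B$ is the point defined by that approximation.

(b) Each point of $Z$ with invertible linearization has its sample in the box of some certified approximation.

(c) If two certified approximations define different points of $Z$, a finite computation verifies this.

*Proof.* (a) We first bound the lowest eigenvalue $\nu$ of $d_B^*d_B$ from below. Suppose $\nu\le1$, and let $\eta$ be an eigensection. Elliptic estimates give $\|\eta\|_{H^5}\le C\|\eta\|_2$. Applying $L^{-1}$ to $(\eta,0,0)$ gives $\alpha$ with $d_B^*\alpha=\eta$ and $\|\alpha\|_2\le C\|\eta\|_2$. Hence
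$$\|\eta\|_2^2=\langle\alpha,d_B\eta\rangle\le C\sqrt\nu\,\|\eta\|_2^2 .$$
So $(d_B^*d_B)^{-1}:H^5\to H^7$ has an effective bound in terms of $M$.

Apply the contraction principle to the equation $d_B^*(e^\eta(B+\alpha)-B)=0$ for $\eta\in H^7$. For effectively small $\|\alpha\|_{H^6}$, it shows that $B+\alpha$ is gauge equivalent to $B+\alpha'$ with
$$d_B^*\alpha'=0,\qquad\|\alpha'\|_{H^6}\le C\|\alpha\|_{H^6}.$$
Choose $\varepsilon$ so that this procedure takes every solution within $\varepsilon$ of $(B,y)$ to a zero of $\Psi$ in the ball of radius $\rho$. Then choose $m$ by Lemma 6. Uniqueness of the zero proves (a).

(b) Take a smooth representative of the given point. By Lemma 7, a single $M$ works for all sufficiently close rational pairs $(B,y)$. This fixes $\rho$, $\varepsilon$ and $m$. As $(B,y)$ approaches the given point, both $\Psi(0)$ and $\Delta_m$ tend to zero. So all the required inequalities eventually hold.

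(c) Suppose two connections on $E$ with determinant $\theta$ have equal holonomy traces on all polygons with algebraic vertices. By continuity they have equal traces on all loops. Their unitary holonomy representations are then equivalent, so the connections are isomorphic. The determinant of the isomorphism is constant, and multiplying by a scalar makes it $1$.

Distinct points of $Z$ therefore differ in their $Y$-coordinate or in one of these traces. All these quantities are computable, so a search finds the difference. ∎

## 7. The algorithm

For fixed rational data we describe a procedure with two properties:

- If it halts, the data are good and its output is $\#Z$.
- If the data are good, it halts.

Every search below runs all of its verification attempts in parallel, by dovetailing.

### Step 1. Bound the curvature on each relevant $Z(j,I)$

Let $P(l,\rho)$ be the statement that no connection in $Z(j,I)$ has $l$ disjoint heavy balls of radii at most $\rho$.

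Since $4\kappa$ is an integer, $l_0\ge\kappa+\frac14$. Hence $l_0(8\pi^2-\delta)>8\pi^2\kappa$, and $P(l_0,r_0)$ holds. We descend on $l$.

Suppose $P(l+1,\rho)$ has been established, with $l\ge1$ and $\rho\le r_0$. Put
$$\mathcal E=8\pi^2(\kappa-j)-l(8\pi^2-\delta).$$
Let $b_m$ be the bound on curvature and its first derivative given by Lemma 5 at radius $\min(\rho,2^{-m-1})$. Using (S3), search for $n\ge n_0$ with $2^{-n}\le\rho$ such that $\mathsf S_n(I,l,\mathcal E,b)$ has no solution.

*If the search succeeds, then $P(l,2^{-n})$ holds.* Otherwise some $([A],y)\in Z(j,I)$ has $l$ disjoint heavy balls of radii at most $2^{-n}$. Form $V$ by choosing, for each centre, a vertex of a simplex containing it.

Let $m\le n/2$ and $x\in\bigcup\mathcal T_m$. By the choice of $n_0$, the ball of radius $\min(\rho,2^{-m-1})$ about $x$ misses all $l$ heavy balls. By $P(l+1,\rho)$ it is not heavy. So Lemma 5 gives the bound $b_m$ at $x$.

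Also, $\bigcup\mathcal T_m$ misses the heavy balls, so it carries energy at most $\mathcal E$. By (S1) the system has a solution, which is a contradiction.

*For good data the search succeeds.* Otherwise (S2) gives a nonempty $Z(j',I')$ with
$$8\pi^2(\kappa-j')\le\mathcal E\le8\pi^2(\kappa-j-l)+1 .$$
As $j'$ is an integer, $j'\ge j+l\ge1$. Moreover $\sum_{i\notin I'}d_i\le4j+4l\le4j'$. So $(j',I')$ is relevant, contradicting goodness.

The descent ends with $P(1,\rho)$ for a known $\rho>0$. Lemma 5 then gives a known bound $b$ for $|\nabla_A^aF_A^0|$, $a\le12$, on all of $Z(j,I)$.

### Step 2. Exclude the lower strata

For each relevant pair with $j\ge1$, search for $n\ge n_0$ such that
$$\mathsf S_n\big(I,0,8\pi^2(\kappa-j),b\big)$$
has no solution. Here $b$ is the constant bound from Step 1.

By (S1), success proves that $Z(j,I)=\varnothing$. If the search never succeeds, (S2) gives a nonempty $Z(j',I)$ with $j'\ge j$. This is impossible for good data.

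### Step 3. List the points of $Z$

Search for a finite, possibly empty, list of certified approximations and an integer $n\ge n_0$, at least as large as all their levels $m(M)$, such that:

1. The approximations define pairwise distinct points of $Z$.
2. The system $\mathsf S_n(\{1,\dots,k\},0,8\pi^2\kappa,b)$ has no solution whose coarsenings lie outside all their boxes.

The first condition is verified by Lemma 8(c). Lying outside a box is a non-strict inequality for a computable continuous function, so the second is verified as in (S3).

Suppose the search succeeds. By (S1), the sample of every point of $Z$ solves the system, and so lies in one of the boxes. By Lemma 8(a), the list contains every point of $Z$, and by the first condition it contains each exactly once. All these points have invertible linearization. Together with Step 2, this proves that the data are good. Compute the signs by Lemma 7 and output their sum.

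Conversely, suppose the data are good. Then $Z$ is finite. By Lemma 8(b), choose for each of its points one certified approximation whose box contains its sample. This list satisfies the first condition.

Suppose the second condition failed for all large $n$. Proposition 4, with $V=\varnothing$, would give a limit in $Z(j',\{1,\dots,k\})$ for some $j'\ge0$. Goodness forces $j'=0$. The boxes are open and gauge invariant, so by Proposition 4(a) the sample of this limit lies outside all of them. This contradicts the choice of the list. Hence the search succeeds.

### Proof of the Theorem

Make the reductions of §2.1 and construct the model of Lemma 1. Enumerate all rational data and run the procedure on all of them in parallel.

Good rational data exist by Proposition 2, so some run halts. Any run that halts has proved its data good and has computed $\#Z$. Output $\epsilon(w)4^{-k}\#Z$, which is the required invariant by (2).

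The homology orientation is determined through (F5) by $\omega$, which depends only on the input triangulation. ∎

### Proof of the Corollary

Let $x$ be the point class and $Q$ the intersection form. By [KM, Theorem 1.7],
$$D_X^0\big((1+x/2)e^\alpha\big)=e^{Q(\alpha)/2}\sum_{c}a_c\,e^{c\cdot\alpha}\qquad(\alpha\in H_2(X;\mathbb R)).$$
The sum is over the finitely many basic classes $c\in H^2(X;\mathbb Z)$, and the $a_c$ are nonzero rationals. The same theorem gives
$$|c\cdot\Sigma|\le2\operatorname{genus}(\Sigma)-2-\Sigma\cdot\Sigma$$
for every basic class $c$ and every connected embedded surface $\Sigma$ of positive square.

Since $b^+>0$, the space $H_2(X;\mathbb Q)$ has a basis of integral classes of positive square. Find surfaces representing them by Lemma 1. The inequalities then confine the basic classes to a computable finite set.

For each $c$ in that set, choose a rational polynomial $p_c$ equal to $1$ at $c$ and $0$ at the other members. Then
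$$a_c=p_c(\partial_\alpha)\Big[e^{-Q(\alpha)/2}D_X^0\big((1+x/2)e^\alpha\big)\Big]_{\alpha=0},$$
where the value is zero exactly when $c$ is not basic. The right side involves finitely many Donaldson invariants, and the Theorem computes them. ∎
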